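\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\RE}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Zeros of Hurwitz and Lerch zeta-functions]
{A positive proportion of zeros off the critical line for Hurwitz and Lerch zeta-functions with an irrational parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gonek showed for six rational values of $\alpha$ that a positive proportion of the zeros of the Hurwitz zeta-function $\zeta(s,\alpha)$ lie off the critical line.
We treat irrational $\alpha$, and prove that each side of the line carries a positive proportion of the zeros.
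This holds at all large heights if $\alpha$ is not a Liouville number, and along a sequence of heights for every irrational $\alpha$.
In the former case we also obtain an asymptotic formula for the horizontal distribution of the zeros on both sides of the line.
The results extend to the Lerch zeta-function.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zeros of the Hurwitz zeta-function}
Let $s=\sigma+it$ and $0<\alpha\le1$.
The Hurwitz zeta-function is the meromorphic continuation of the series $\zeta(s,\alpha)=\sum_{n\ge0}(n+\alpha)^{-s}$.
For $\alpha\ne1/2,1$ it has infinitely many zeros in $\sigma>1$.
This was proved by Davenport and Heilbronn \cite{DH} for rational and transcendental $\alpha$, and by Cassels \cite{Ca} for algebraic irrational $\alpha$.
However, only $O(T)$ zeros up to height $T$ stay a fixed distance away from the critical line $\sigma=1/2$, while the total number is asymptotic to $(T/2\pi)\log T$.
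Results of this kind therefore leave open whether almost all zeros lie on the line.
Gonek \cite{Go} answered this question in six cases.

\begin{theorem}[Gonek]
Let $\alpha\in\{\frac13,\frac23,\frac14,\frac34,\frac16,\frac56\}$.
There is a constant $c<1$ such that $\zeta(1/2+it,\alpha)$ has at most $(c+o(1))(T/2\pi)\log T$ zeros with $0<t\le T$.
\end{theorem}

For these values $\zeta(s,\alpha)$ is a combination of two Dirichlet $L$-functions, and the proof compares their zeros.
No such expression is available for irrational $\alpha$.
To our knowledge, the literature does not decide the question for any irrational $\alpha$.

\subsection{Irrational parameters}
Put $e(x)=e^{2\pi ix}$.
For $0<\lambda,\alpha\le1$, the Lerch zeta-function is the continuation of
\[
L(\lambda,\alpha,s)=\sum_{n\ge0}\frac{e(\lambda n)}{(n+\alpha)^s},
\]
so that $\zeta(s,\alpha)=L(1,\alpha,s)$.
By a zero we always mean a zero $\beta+i\gamma$ with $-1\le\beta\le2$, counted with multiplicity.
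At large heights these are the non-trivial zeros.
By Garunk\v{s}tis and Laurin\v{c}ikas \cite{GL}, the number of those with $0<\gamma\le T$ is
\begin{equation}\label{total}
N(T)=\frac{T}{2\pi}\log\frac{T}{2\pi e\alpha\lambda}+O(\log T).
\end{equation}
In a fixed strip to the right of the critical line, Mine \cite{Mi} obtained the following analogue of a theorem of Borchsenius and Jessen \cite{BJ}, with a quantitative error term for almost all $\alpha$.

\begin{theorem}[Mine]
Suppose that the numbers $\log(n+\alpha)$, $n\ge0$, are linearly independent over $\mathbb{Q}$, and fix $1/2<\sigma_1<\sigma_2$.
Then $L(\lambda,\alpha,s)$ has $(C+o(1))T$ zeros with $\sigma_1<\beta<\sigma_2$ and $0<\gamma<T$, where $C=C(\sigma_1,\sigma_2,\alpha)$.
\end{theorem}

On the critical line, Heap and Sahay \cite{HS} conjectured that $\zeta(1/2+it,\alpha)/\sqrt{\log T}$ has a Gaussian limit distribution for almost all $\alpha$.
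In support of this they proved the following bound.

\begin{theorem}[Heap--Sahay]\label{tHS}
If $\alpha$ is irrational with irrationality exponent less than $3$, then $\int_T^{2T}|\zeta(1/2+it,\alpha)|^4\,dt\ll_\alpha T(\log T)^2$.
\end{theorem}

\subsection{Statements of results}
Let $\|x\|$ be the distance from $x$ to the nearest integer.

\begin{defin}
Let $0<\eta\le1/4$.
A height $T$ is \emph{$\eta$-admissible} for a real number $\xi$ if $\|q\xi\|\ge T^{-1/3}$ for all integers $1\le q\le T^\eta$.
\end{defin}

Every irrational number has arbitrarily large $1/4$-admissible heights.
If it is not a Liouville number, then all large heights are $\eta$-admissible for some $\eta$; see Lemma \ref{ladm}.
For $\delta\ge0$, let $N^+(\delta,T)$ and $N^-(\delta,T)$ count the zeros of $L(\lambda,\alpha,s)$ with $T<\gamma\le2T$ that satisfy $\beta>1/2+\delta$ and $\beta<1/2-\delta$, respectively.
Our main result is the following.

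\begin{theorem}\label{tmain}
There is a constant $c(\eta)>0$ with the following property.
Fix $0<\lambda,\alpha\le1$.
If $T$ is sufficiently large and $\eta$-admissible for $\alpha$ or for $\lambda$, then for both signs
\[
N^\pm\Big(\frac1{\log T},T\Big)\ge c(\eta)\,T\log T .
\]
\end{theorem}

Let $N_0(T)$ be the number of zeros with $\beta=1/2$ and $0<\gamma\le T$.

\begin{corollary}\label{cmain}
There is an absolute constant $c_0>0$ such that
\[
\liminf_{T\to\infty}\frac{N_0(T)}{N(T)}\le1-c_0
\]
whenever $\alpha$ or $\lambda$ is irrational.
If one of them is irrational and not a Liouville number, then $\limsup_{T\to\infty}N_0(T)/N(T)<1$.
\end{corollary}

Thus there is no irrational $\alpha$ for which almost all zeros of $\zeta(s,\alpha)$ lie on the critical line.
The second assertion covers all algebraic irrational numbers, as well as $e-2$, $\pi-3$ and $\log2$.
We do not prove it for Liouville numbers, and we do not determine whether $N_0(T)=o(N(T))$.

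Beyond the scale $1/\log T$ we obtain an asymptotic formula.

\begin{theorem}\label{thor}
Suppose that each of $\lambda,\alpha$ is either $1$ or an irrational non-Liouville number, and that they are not both $1$.
If $\delta\to0$ and $\delta\log T\to\infty$, then for both signs
\[
N^\pm(\delta,T)\sim\frac{T}{4\pi\delta}.
\]
If $\alpha$ is irrational and non-Liouville, the formula for $N^+$ holds for every $\lambda$.
\end{theorem}

This is the density of zeros of the hyperbolic Gaussian analytic function \cite{PV}, which is the scaling limit of Dirichlet series with independent coefficients \cite{BDIM}.
Theorem \ref{tmain} will be deduced from a result on the values on the critical line itself.

\begin{theorem}\label{tlog}
Under the assumptions of Theorem \ref{tmain},
\[
\frac1T\int_T^{2T}\Big(\log|L(\lambda,\alpha,\tfrac12+it)|-\tfrac12\log\log T\Big)^2dt\ll_\eta1 .
\]
\end{theorem}

Theorem \ref{tHS} shows that $|\zeta(1/2+it,\alpha)|$ has order $\sqrt{\log T}$ for a positive proportion of $t$.
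Theorem \ref{tlog} gives this for a proportion arbitrarily close to $1$, under a weaker Diophantine hypothesis.
For the Riemann zeta-function the estimate is false, by Selberg's central limit theorem.

\medskip

The paper is organized as follows.
Section \ref{s2} collects facts on admissible heights and mean squares.
In Section \ref{s3} we show that any fixed number of moments of a short initial part of the series agree with those of a sum of independent random variables.
The numbers $\log(n+\alpha)$ may be linearly dependent or badly spaced, so we have to count their exact and approximate relations.
Theorem \ref{tlog} is proved in Section \ref{s4}.
A short sum does not approximate the function on the critical line, but it does so at distance $M/\log T$ when $M$ is large.
We use it to find a nearby point where the function is not small, outside a proportion $O(M^{-40})$ of the heights.
Carrying this information back to the line costs only a smaller power of $M$.
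In Section \ref{s5} we deduce Theorems \ref{tmain} and \ref{thor}.
The passage from a limit distribution to a zero count, through a moment bound for the logarithm and Littlewood's lemma, is the one used for fixed $\sigma>1/2$ in \cite{LLR} and \cite{Mi}.

\medskip

We write $\E_T$ and $\PP_T$ for expectation and probability when $t$ is uniform in $[T,2T]$.
Constants implied by $O$ and $\ll$ depend at most on $\eta$, and on $k$ and $\varepsilon$ where these occur.
Those implied by $O_*$ and $\ll_*$ may also depend on $\lambda$, $\alpha$ and the function under consideration.
In Sections \ref{s2}--\ref{s4} we assume that
\[
1/\log T\le\delta\le\delta_0,
\]
where $\delta_0$ is small and $T$ is large in terms of all these fixed data.

\section{Preliminaries}\label{s2}

\subsection{Admissible heights}

\begin{lemma}\label{ladm}
An irrational number $\xi$ has arbitrarily large $1/4$-admissible heights.
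If its irrationality exponent $\mu$ is finite, then every large $T$ is $1/(3\mu)$-admissible for $\xi$.
\end{lemma}

\begin{proof}
If $Q$ is the denominator of a convergent to $\xi$, then $\|q\xi\|\ge1/(2Q)$ for $1\le q<Q$.
Hence $T=(2Q)^3$ is $1/4$-admissible when $Q>8$.
The second assertion holds because $\|q\xi\|\ge q^{-\mu}$ for all large $q$.
\end{proof}

Admissibility concerns linear polynomials only.
The next lemma extracts from it what we need in higher degree.
The height of a polynomial is the largest absolute value of its coefficients.

\begin{lemma}\label{lfactor}
Let $k\ge2$, $\theta=\eta/(30k^3)$ and $X=T^\theta$, where $T$ is large and $\eta$-admissible for $\alpha$.
There is a polynomial $f\in\Z[x]$ with $2\le\deg f\le k$ that divides, in $\Z[x]$, every $P\in\Z[x]$ of degree at most $k$ and height at most $(4X)^k$ with $|P(\alpha)|\le T^{-2/5}$.
\end{lemma}

\begin{proof}
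We may assume that a non-zero $P$ of this kind exists.
By Gelfond's inequality, the non-constant irreducible factors of all such $P$ have height $O(X^k)$.
Let $g\ne\pm h$ be two of them.
Their resultant is a non-zero integer of the form $Ug+Vh$, where $U,V$ have degree less than $k$ and height $O(X^{k(2k-1)})$.
Evaluating at $\alpha$ gives $\max(|g(\alpha)|,|h(\alpha)|)\ge X^{-2k^2}$.
So there is an irreducible $f_0$ such that $|g(\alpha)|\ge X^{-2k^2}$ for all these factors $g\ne\pm f_0$.
If $f_0^j$ exactly divides $P$, then
\[
|f_0(\alpha)|^j\le T^{-2/5}X^{2k^3}<T^{-1/3},
\]
and in particular $j\ge1$.
If $\deg f_0\ge2$, take $f=f_0$.
Otherwise $\pm f_0=qx-a$ with $1\le q\ll X^k$, so that $q\le T^\eta$ and $|f_0(\alpha)|\ge T^{-1/3}$.
Then $j\ge2$ for every $P$, and we take $f=f_0^2$.
\end{proof}

\subsection{The functional equation and mean squares}
We say that $Z(s)$ is \emph{of type $(\lambda,\alpha)$} if it is holomorphic for $t>1$ and
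\[
Z(s)=L(\lambda,\alpha,s)+O_*(e^{-t})
\]
there, uniformly for $\sigma$ in each bounded interval.
Since $n+\alpha\ge(n+1)\alpha$, we have $|L(\lambda,\alpha,s)|\ge2-\zeta(3)$ for $\sigma\ge3$.
Hence
\begin{equation}\label{far}
|Z(s)|\ge1/2\qquad(3\le\sigma\le60,\ t\text{ large}).
\end{equation}

Lerch's functional equation \cite[Chapter 2]{LG} states that
\begin{multline*}
L(\lambda,\alpha,1-s)=\frac{\Gamma(s)}{(2\pi)^{s}}
\Big(e^{\pi is/2}e(-\alpha\lambda)L(-\alpha,\lambda,s)\\
+e^{-\pi is/2}e\big(\alpha(1-\{\lambda\})\big)L(\alpha,1-\{\lambda\},s)\Big).
\end{multline*}
Define $L^*$ by $\overline{L(\lambda,\alpha,1-\bar s)}=(2\pi)^{-s}\Gamma(s)e^{-\pi is/2}e(\alpha\lambda)L^*(s)$.
Then $L^*$ is of type $(\alpha,\lambda)$, and Stirling's formula gives
\begin{equation}\label{fe}
|L(\lambda,\alpha,1-\sigma+it)|=(1+O(1/t))\Big(\frac t{2\pi}\Big)^{\sigma-1/2}|L^*(\sigma+it)|
\end{equation}
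for $0\le\sigma\le1$.

To treat two vertical lines at once, we let $\sigma_0$ satisfy
\begin{equation}\label{lines}
\text{either}\quad\sigma_0=\tfrac12+\delta,\qquad\text{or}\quad\sigma_0=\tfrac12\ \text{ and }\ \delta=1/\log T .
\end{equation}

\begin{lemma}\label{lms}
Let $Z$ be of type $(\lambda,\alpha)$, with arbitrary $0<\lambda,\alpha\le1$, and let $s=\sigma+i\tau$ with $|\tau|\le30$.
\begin{itemize}
\item[(i)] If $\sigma_0-3\delta/4\le\sigma\le60$, then $\E_T|Z(s+it)|^2\ll1/\delta$.
\item[(ii)] If $\sigma=1/2+\Delta$ with $\delta\le\Delta\le\sqrt\delta$, and $1\le X\le T$, then
\[
\E_T\Big|Z(s+it)-\sum_{0\le n\le X}\frac{e(\lambda n)}{(n+\alpha)^{s+it}}\Big|^2\ll\frac{X^{-2\Delta}}{\Delta}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $1/4\le\sigma\le60$ and $T\le t\le2T$, the standard approximation by a partial sum \cite[Section 3.1]{LG} gives
\[
Z(s+it)=\sum_{0\le n\le T/\lambda}\frac{e(\lambda n)}{(n+\alpha)^{s+it}}+O_*(T^{-\sigma}).
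\]
By the mean value theorem of Montgomery and Vaughan \cite{MV}, the part of this sum over a set $I$ has mean square
\[
\sum_{n\in I}\frac{1+O((n+1)/T)}{(n+\alpha)^{2\sigma}}
=\sum_{n\in I}\frac1{(n+\alpha)^{2\sigma}}+O_*(T^{1-2\sigma}+T^{-1/2}).
\]
Both assertions follow.
The error terms and the term $n=0$ are absorbed because $\delta_0$ is small.
\end{proof}

\section{Moments of short Dirichlet polynomials}\label{s3}
In this section and the next we assume one of the following.
\begin{itemize}
\item[(A)] $T$ is $\eta$-admissible for $\alpha$, and $\lambda$ is arbitrary.
\item[(B)] $\alpha=1$, and $\lambda$ is irrational and non-Liouville. In this case we put $\eta=1/4$.
\end{itemize}
Case (B) is needed only for Theorem \ref{thor}, where it describes the left side of the critical line for $\zeta(s,\alpha)$.

Let $\omega_0,\omega_1,\dots$ be independent and uniformly distributed on the unit circle.
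For an interval $I$ put
\[
S_I(s)=\sum_{n\in I}\frac{e(\lambda n)}{(n+\alpha)^s},\qquad
S_I^\omega(s)=\sum_{n\in I}\frac{\omega_n}{(n+\alpha)^s}.
\]

\begin{proposition}\label{pmom}
Let $k\ge2$, $\theta=\eta/(30k^3)$ and $X=T^\theta$.
There is $c=c(k,\lambda)>0$ with the following property.
Let $I\subset[Y,X]$ with $Y\ge0$, and let $0\le r,r'\le k$.
Let $s_1,\dots,s_r,s'_1,\dots,s'_{r'}$ have modulus at most $2$ and real part at least $\sigma_1\ge1/2$.
Then
\begin{multline*}
\E_T\prod_{a\le r}S_I(s_a+it)\prod_{b\le r'}\overline{S_I(s'_b+it)}\\
=\E\prod_{a\le r}S^\omega_I(s_a)\prod_{b\le r'}\overline{S^\omega_I(s'_b)}
+O_*\big(H^k(1+Y)^{-c}+T^{-1/4}\big),
\end{multline*}
where $H=1+\sum_{n\in I}(n+1)^{-2\sigma_1}$.
\end{proposition}

The proof uses one counting lemma for each case.
We call a tuple $(n_1,\dots,n_r;m_1,\dots,m_{r'})$ with $r,r'\le k$ \emph{reduced} if it is non-empty and $n_i\ne m_j$ for all $i,j$.

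\begin{lemma}\label{lA}
Let $f\in\Z[x]$ with $2\le\deg f\le k$, and let $N\ge1$.
Consider the reduced tuples of non-negative integers in which $m_1$ is a largest entry, $N\le m_1+1<2N$, and $f$ divides $\prod_i(x+n_i)-\prod_j(x+m_j)$ in $\Z[x]$.
The sum of $\prod_j(m_j+1)^{-1}$ over these tuples is $O(N^{-1/(3k)})$, uniformly in $f$.
\end{lemma}

\begin{lemma}\label{lB}
Suppose that $\|q\lambda\|\gg_*q^{-\mu}$ for all $q\ge1$, where $\mu\ge1$, and let $N\ge1$.
Consider the reduced tuples of positive integers with $\prod n_i=\prod m_j$ whose largest entry lies in $[N,2N)$.
Restrict each entry to a prescribed interval with at most $k$ points removed.
If all $z_i,z'_j$ have modulus at most $2$ and real part at least $1/2$, then the sum over these tuples satisfies
\[
\sum e\Big(\lambda\Big(\sum_in_i-\sum_jm_j\Big)\Big)\prod_in_i^{-z_i}\prod_jm_j^{-z'_j}\ll_*N^{-1/(9k\mu)} .
\]
\end{lemma}

For a fixed irreducible $f$, Heap, Sahay and Wooley \cite{HSW} bounded the unweighted number of such relations in a cube, and the divisibility \eqref{div} below is taken from their work.
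Lemma \ref{lA} must also handle entries of very different sizes and a polynomial $f$ that varies with $T$.
Case (B) is related to the fourth moment computation in \cite{HS} and to the central limit theorem of Soundararajan and Xu \cite{SX} for additively twisted random multiplicative functions.

\begin{proof}[Proof of Proposition \ref{pmom} assuming Lemmas \ref{lA} and \ref{lB}]
Expand the product as a sum over tuples $(n_i;m_j)$, and put $A(x)=\prod(x+n_i)$, $B(x)=\prod(x+m_j)$.
The tuples with $A=B$ give exactly the expectation on the right.
If $|A(\alpha)-B(\alpha)|\ge T^{-1/2}$, then $\E_T(A(\alpha)/B(\alpha))^{-it}\ll T^{-1/2}X^k$.
These tuples contribute $\ll_*T^{-1/2}X^{3k}\le T^{-1/4}$.

There remain the tuples with $A\ne B$ and $|A(\alpha)-B(\alpha)|<T^{-1/2}$.
For $i=1,\dots,r$ in turn, match $n_i$ with the first unmatched $m_j$ equal to it, if there is one.
The unmatched entries form a reduced tuple, whose largest entry is at least $Y$.
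There are $O(1)$ possible matchings, and summing over the values of the matched pairs costs a factor $O_*(H^k)$.
So it suffices to fix the matching and these values, and to bound the sum over the reduced tuples by $O_*((1+Y)^{-c})$.

In case (A), let $A_1,B_1$ be the polynomials of the reduced tuple.
Then $|A_1(\alpha)-B_1(\alpha)|\le\alpha^{-k}T^{-1/2}\le T^{-2/5}$.
Hence $A_1-B_1$ is divisible by the polynomial $f$ of Lemma \ref{lfactor}.
Also $A_1(\alpha)\asymp B_1(\alpha)$, since both are at least $\alpha^k$.
The summand is therefore $\ll_*\prod(m_j+1)^{-1}$, and likewise $\ll_*\prod(n_i+1)^{-1}$.
By symmetry we may assume that $m_1$ is a largest entry.
Now sum Lemma \ref{lA} over dyadic $N$.

In case (B), replace each entry $n$ by $n+1$.
The condition $|A(1)-B(1)|<1$ becomes $\prod n_i=\prod m_j$.
Given the matching and the matched values, the matching rule imposes only two conditions on the other entries: they form a reduced tuple, and each avoids certain matched values.
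So we may sum Lemma \ref{lB} over dyadic $N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lA}]
Put $F(n)=|f(-n)|$ and $d=\deg f$.
We first show that, for an integer $D\ge1$ and a real number $E\ge1$,
\begin{equation}\label{count}
\#\{n\in\Z:\ D\mid F(n),\ F(n)\le DE\}\ll D^\varepsilon E^{1/2}.
\end{equation}
Let $p^a$ exactly divide $D$.
If $\xi\in\overline{\mathbb{Q}}_p$ is a root of $f$ nearest to $x$, the ultrametric inequality gives $|f(y)|_p\le|f(x)|_p$ whenever $|y-\xi|_p\le|x-\xi|_p$.
Hence the set $\{x:|f(x)|_p\le p^{-a}\}$ is a union of at most $d$ discs of positive radius, centred at the roots.
Each disc meets $\Z$ in a residue class or not at all.
By the Chinese remainder theorem, $\{n:D\mid F(n)\}$ is a union of $O(D^\varepsilon)$ residue classes.
On one such class $n=n_0+D'u$, the quotient $f(-n)/D$ is an integer-valued polynomial in $u$ of degree $d$.
Its leading coefficient is thus at least $1/d!$ in absolute value.
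If its value is at most $E$ in absolute value, then $u$ is within $(d!E)^{1/d}$ of one of its complex roots.
As $d\ge2$, this proves \eqref{count}.

Now take a tuple as in the lemma.
Substituting $x=-m_j$ and $x=-n_i$ gives
\begin{equation}\label{div}
F(m_j)\ \Big|\ \prod_i(n_i-m_j),\qquad F(n_i)\ \Big|\ \prod_j(n_i-m_j).
\end{equation}
The products are non-zero, so all these values of $F$ lie in $[1,(2N)^k]$.
Put
\[
g_{ij}=\gcd(F(n_i),n_i-m_j)=\gcd(F(m_j),n_i-m_j).
\]
By \eqref{div}, $F(m_j)\mid\prod_ig_{ij}$ and $F(n_i)\mid\prod_jg_{ij}$.
In particular $F(n_i)\mid\prod_jF(m_j)$.
Since $F$ takes each value at most $2k$ times, the $m_j$ determine the $n_i$ up to $O(N^\varepsilon)$ choices.

Fix $m_2,\dots,m_{r'}$ and put $\Pi=\prod_{j\ge2}F(m_j)$.
We count the possible values of $m_1$.
By \eqref{count}, only $O(N^{1/2})$ of them have $F(m_1)\le N$.
For each of the others there is an $i$ with $N^{1/k}<g_{i1}\le2N$.
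Suppose that $E/2<g_{i1}\le E$, where $E$ is a power of $2$.
Since $F(n_i)\mid g_{i1}\Pi$, the divisor $D=\gcd(F(n_i),\Pi)$ of $\Pi$ satisfies $F(n_i)\le DE$.
By \eqref{count}, there are $O(N^\varepsilon E^{1/2})$ choices for $n_i$.
There are then $O(N^\varepsilon)$ choices for the divisor $g_{i1}$ of $F(n_i)$, and $O(N/E)$ choices for $m_1\equiv n_i\pmod{g_{i1}}$.
Summing over $E$, we find $O(N^{1-1/(2k)+\varepsilon})$ values of $m_1$ in all.

Each of them has weight at most $1/N$, and the sum over $m_2,\dots,m_{r'}$ contributes a factor $O((\log2N)^k)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lB}]
We may assume that $N\ge2$, so that $r,r'\ge1$.
We use a well-known parametrization; compare \cite{VW}.
The solutions of $\prod n_i=\prod m_j$ correspond bijectively, through
\[
n_i=\prod_ja_{ij},\qquad m_j=\prod_ia_{ij},
\]
to the matrices $(a_{ij})$ of positive integers with $\gcd(a_{ij},a_{i'j'})=1$ whenever $i<i'$ and $j>j'$.
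(For each prime, the matrix of exponents is found from its row and column sums by filling it greedily from the upper left corner.)
The summand has modulus at most $\prod a_{ij}^{-1}$.

Split the sum according to the position $(i,j)$ of the first largest entry $g=a_{ij}$.
Then $g\ge G:=N^{1/k}$.
Write $n_i=gu$ and $m_j=gv$.
The numbers $u,v$ are products of disjoint sets of the other entries, and $h=u-v\ne0$ because the tuple is reduced.
Fix all entries other than $g$.
Then $g$ runs over $O(1)$ subintervals of $[G,2N]$, subject to $\gcd(g,Q)=1$ for some $Q\le(2N)^{k^2}$.
The summand depends on $g$ through $e(\lambda hg)g^{-w}$, where $\RE w\ge1$ and $|w|\le4$.
By M\"obius inversion and partial summation, the sum of this factor over $g$ is
\begin{equation}\label{gsum}
\ll\sum_{d\mid Q}\min\Big(\frac{\log 2N}{d},\frac1{G\|\lambda hd\|}\Big).
\end{equation}

Put $V=G^{1/(8\mu)}$.
Call an integer $h$ exceptional if $\|\lambda hd\|<G^{-1/2}$ for some $1\le d\le V$.
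If $h$ is not exceptional, then \eqref{gsum} is $O(N^\varepsilon/V)$, and summing over the other entries costs only a power of $\log2N$.

Let $h\ne h'$ be exceptional, with corresponding $d,d'$.
Then $\|\lambda dd'(h-h')\|<2VG^{-1/2}$, so that
\[
V^2|h-h'|\gg_*(G^{1/2}/V)^{1/\mu}\ge V^3 .
\]
The exceptional integers, which include $0$, are therefore $\gg_*V$ apart.
Summing first over the larger of $u$ and $v$, we obtain
\[
\sum_{\substack{u,v\le2N,\ u\ne v\\u-v\text{ exceptional}}}\frac1{uv}\ll_*\frac{(\log2N)^2}{V}.
\]
The bound \eqref{gsum} is always $O(N^\varepsilon)$, and $u,v$ have $O(N^\varepsilon)$ factorizations into matrix entries.
So the exceptional $h$ also contribute $O_*(N^\varepsilon/V)$.
Since $V=N^{1/(8k\mu)}$, the lemma follows.
\end{proof}

We record the form in which Proposition \ref{pmom} will be used.
Given $k$, take $X=T^\theta$ and $Y=\delta^{-(k+15)/c}$.
Then $Y<X$, because $\delta\ge1/\log T$.
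Write
\[
S_0=S_{[0,Y)},\qquad S=S_{[Y,X]},\qquad S^\omega=S^\omega_{[Y,X]} .
\]
For points of modulus at most $2$ and real part at least $1/2+\delta$, we have
\begin{equation}\label{head}
\E_T|S_0(s+it)|^{2k}\ll_*\log^k(1/\delta)
\end{equation}
and, for $r,r'\le k$,
\begin{equation}\label{mid}
\E_T\prod_{a\le r}S(s_a+it)\prod_{b\le r'}\overline{S(s'_b+it)}
=\E\prod_{a\le r}S^\omega(s_a)\prod_{b\le r'}\overline{S^\omega(s'_b)}+O(\delta^{14}).
\end{equation}
Comparison of a sum with an integral also gives
\begin{equation}\label{cov}
\E\,S^\omega(s)\overline{S^\omega(s')}=\frac{Y^{-w}-X^{-w}}{w}+O(1),\qquad w=s+\overline{s'}-1 .
\end{equation}

\section{Proof of Theorem \ref{tlog}}\label{s4}

\begin{proposition}\label{plog}
Assume \textup{(A)} or \textup{(B)}.
Let $Z$ be of type $(\lambda,\alpha)$, and let $\sigma_0$ be as in \eqref{lines}.
Then
\[
\E_T\log^2\big|\sqrt\delta\,Z(\sigma_0+it)\big|\ll1 .
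\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tlog} assuming Proposition \ref{plog}]
Take $\sigma_0=1/2$ and $\delta=1/\log T$.
If $T$ is admissible for $\alpha$, apply case (A) to $Z(s)=L(\lambda,\alpha,s)$.
If it is admissible for $\lambda$, apply case (A) to $Z=L^*$, which is of type $(\alpha,\lambda)$, and use \eqref{fe}.
\end{proof}

For the proof of the proposition we put
\[
G_t(z)=\sqrt\delta\,Z(\sigma_0+it+\delta z).
\]

\subsection{Simultaneous small values}

\begin{lemma}\label{lsmall}
There is $M_0=M_0(\eta)\ge4$ such that, for integers $M_0\le M\le(3/\delta)^{1/3}$,
\[
\PP_T\Big(\max_{1\le j\le M}|G_t(M+ijM)|<M^{-2}\Big)\ll M^{-40}.
\]
\end{lemma}

\begin{proof}
Write $s_j=\sigma_0+\delta(M+ijM)=1/2+\Delta+ijM\delta$.
Then $|s_j|\le2$ and $M\delta\le\Delta\le2M\delta\le3\delta^{2/3}$.
We use \eqref{head}--\eqref{cov} with $k=80$.
For a function $F$ put
\[
V(F)=\frac{2\Delta}{M}\sum_{j=1}^M|F(s_j+it)|^2 ,
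\]
and let $V^\omega=(2\Delta/M)\sum_j|S^\omega(s_j)|^2$.

By \eqref{cov}, $v:=\E V^\omega=Y^{-2\Delta}-X^{-2\Delta}+O(\Delta)$.
Here $\Delta\log Y$ is small and $X^{-2\Delta}\le e^{-2\theta M}$.
So $1/2\le v\le2$ if $M_0$ is large enough.
Moreover $V^\omega-v=\sum_{n\ne m}b_{nm}\omega_n\overline{\omega_m}$, where, again by \eqref{cov},
\begin{align*}
\sum_{n\ne m}|b_{nm}|^2
&\le\Big(\frac{2\Delta}M\Big)^2\sum_{j,j'}\big|\E\,S^\omega(s_j)\overline{S^\omega(s_{j'})}\big|^2\\
&\ll\frac1{M^2}\sum_{j,j'}\frac1{1+|j-j'|^2}\ll\frac1M .
\end{align*}
Bonami's inequality \cite{Bo} states that the $L^p$ norm of a real polynomial of degree $2$ in independent random signs is at most $p-1$ times its $L^2$ norm, for $p\ge2$.
Multiplying the $\omega_n$ by independent random signs does not change their distribution.
Applying the inequality conditionally on the $\omega_n$, we get $\E(V^\omega-v)^{80}\ll M^{-40}$.
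By \eqref{mid},
\[
\E_T(V(S)-v)^{80}\ll M^{-40}+\delta^{14}\ll M^{-40}.
\]
Next, \eqref{head} and H\"older's inequality give $\E_TV(S_0)^{80}\ll_*(\Delta\log(1/\delta))^{80}$.
Hence $\E_TV(S_0)^{80}\le M^{-40}$, since $\delta$ is small.
Finally, Lemma \ref{lms} (ii) gives
\[
\E_TV(Z-S_0-S)\ll e^{-2\theta M}\ll M^{-40}.
\]

By Markov's inequality, outside a set of probability $O(M^{-40})$ we have
\[
V(S)\ge1/4,\qquad V(S_0)\le1/64,\qquad V(Z-S_0-S)\le1/64 .
\]
Since $V^{1/2}$ is a seminorm, this implies $V(Z)\ge1/16$.
Then for some $j$,
\[
|G_t(M+ijM)|^2\ge\frac{\delta}{32\Delta}\ge\frac1{64M}\ge M^{-4}.\qedhere
\]
\end{proof}

\subsection{A local estimate}
We need the following form of Cartan's estimate, in which the dependence on the radius is polynomial.

\begin{lemma}\label{lcartan}
Let $R\ge2$.
Let $G$ be holomorphic in a neighbourhood of the disc $|z-R|\le R+1/2$, with $|G|\le B$ on this disc.
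If $|w-R|\le R$ and $G(w)\ne0$, then
\[
\Big(\int_0^1\log^2\frac{B}{|G(iy)|}\,dy\Big)^{1/2}\ll R^3\log\frac B{|G(w)|}.
\]
\end{lemma}

\begin{proof}
Map the disc affinely onto the unit disc, and keep the same letters.
The point $w$ and the images $z$ of the points $iy$ are then at distance at least $\kappa=1/(5R)$ from the unit circle.
Dividing $G$ by the finite Blaschke product of its zeros $\rho$ in the open disc, we obtain
\begin{gather*}
\log\frac B{|G(z)|}=h(z)+\sum_\rho g(z,\rho),\\
g(z,\rho)=\log\Big|\frac{1-\bar\rho z}{z-\rho}\Big|
=\frac12\log\Big(1+\frac{(1-|z|^2)(1-|\rho|^2)}{|z-\rho|^2}\Big),
\end{gather*}
with $h$ harmonic and non-negative.
Harnack's inequality gives $h(z)\le4\kappa^{-2}h(w)$.
The formula for $g$ gives $g(w,\rho)\gg\kappa(1-|\rho|)$.

If $1-|\rho|\le\kappa/2$, then $|z-\rho|\ge\kappa/2$, and so $g(z,\rho)\ll\kappa^{-2}(1-|\rho|)$.
Otherwise we use $g(z,\rho)\le\log(2/|z-\rho|)$, whose $L^2$ norm in $y$ is $\ll\log(1/\kappa)\ll\kappa^{-2}(1-|\rho|)$.
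In both cases the $L^2$ norm of $g(z,\rho)$ is $O(\kappa^{-3}g(w,\rho))$.
The lemma follows from Minkowski's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{plog}}
Let $M$ run over powers of $2$, and take $M_0$ to be one of them.
Let $M_1$ be the least with $M_1^3\delta\ge3$, so that $M_1^3\delta<24$.
Define $M(t)$ to be the least $M$ with $M_0\le M<M_1$ such that $|G_t(M+ijM)|\ge M^{-2}$ for some $1\le j\le M$.
If there is none, put $M(t)=M_1$.
By Lemma \ref{lsmall} applied to $M/2$, and trivially for $M=M_0$,
\begin{equation}\label{stop}
\PP_T(M(t)=M)\ll M^{-40}\qquad(M_0\le M\le M_1).
\end{equation}

Suppose that $M(t)=M$, and put $R=M^3$.
We claim that $|G_t(w)|\ge M^{-2}$ for some $w$ with $|w-R|\le R$.
If $M<M_1$, take $w=M+ijM$ from the definition of $M(t)$.
It lies in this disc because $|w|^2\le2M^4=2R\RE w$.
If $M=M_1$, take $w=R$.
Then \eqref{far} gives $|G_t(R)|\ge\sqrt\delta/2\ge M^{-2}$.

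Let $B_M(t)=1+\max_{|z-R|\le R+1/2}|G_t(z)|$.
By subharmonicity of $|G_t|^2$ and Lemma \ref{lms} (i),
\[
\E_TB_M^2\ll1+\iint_{|z-R|\le R+3/4}\E_T|G_t(z)|^2\,dx\,dy\ll M^6 .
\]
Hence $\E_T\log^4(M^2B_M)\ll\log^4M$.
On the set where $M(t)=M$, Lemma \ref{lcartan} gives
\[
\int_0^1\log^2|G_t(iy)|\,dy\ll M^{18}\log^2(M^2B_M(t)).
\]
By \eqref{stop} and the Cauchy--Schwarz inequality,
\[
\int_0^1\E_T\log^2\big|\sqrt\delta\,Z(\sigma_0+i(t+\delta y))\big|\,dy
\ll\sum_MM^{18}(\log M)^2M^{-20}\ll1 .
\]
For each $y$ the shifted interval $[T+\delta y,2T+\delta y]$ contains $[T+1,2T]$, so only the range $T\le t\le T+1$ remains.
There we apply Lemma \ref{lcartan} to $Z(\sigma_0+iT+z)$ with $R=w=3$.
By \eqref{far} and the polynomial growth of $Z$ in vertical strips, this range contributes $O_*(T^{-1}\log^2T)$.
\qed

\section{Proofs of Theorems \ref{tmain} and \ref{thor}}\label{s5}

\subsection{Littlewood's lemma}
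Put $Z^+(s)=L(\lambda,\alpha,s)$, $Z^-(s)=L^*(s)$ and
\[
\Phi^\pm(u)=\E_T\log|Z^\pm(\tfrac12+u+it)| .
\]

\begin{lemma}\label{llit}
For any $0<\lambda,\alpha\le1$ and $0\le u_1<u_2\le1/4$,
\[
\frac{2\pi}T\int_{u_1}^{u_2}N^\pm(u,T)\,du=\Phi^\pm(u_1)-\Phi^\pm(u_2)+O_*\Big(u_2+\frac{\log T}T\Big).
\]
\end{lemma}

\begin{proof}
Let $n(\sigma)$ count the zeros with $\beta>\sigma$ and $T<\gamma\le2T$.
The function $\alpha^sL(\lambda,\alpha,s)$ tends to $1$ exponentially as $\sigma\to\infty$ and has polynomial growth in vertical strips.
So Littlewood's lemma and the usual bound for the argument \cite[Sections 9.4 and 9.9]{Ti} give
\[
2\pi\int_\sigma^\infty n(x)\,dx=\int_T^{2T}\log|L(\lambda,\alpha,\sigma+it)|\,dt+\sigma T\log\alpha+O_*(\log T)
\]
uniformly for $1/4\le\sigma\le3/4$.
Subtracting two such identities proves the lemma for the plus sign.
By \eqref{total}, for almost all $u$,
\[
N^-(u,T)=\frac T{2\pi}\log T-n(\tfrac12-u)+O_*(T).
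\]
By \eqref{fe},
\[
\E_T\log|L(\lambda,\alpha,\tfrac12-u+it)|=u\log T+\Phi^-(u)+O(u+1/T).
\]
On substituting these, the terms $(u_2-u_1)\log T$ cancel, and the lemma follows for the minus sign.
\end{proof}

\subsection{Proof of Theorem \ref{tmain}}
Let $K\ge1$ be fixed.
Theorem \ref{tlog} and \eqref{fe} bound $\Phi^\pm(0)$ from below.
Lemma \ref{lms} (i), which needs no Diophantine hypothesis, and the concavity of the logarithm bound $\Phi^\pm(K/\log T)$ from above.
Thus there is $C=C(\eta)>0$, independent of $K$, such that for large admissible $T$
\[
\Phi^\pm(0)\ge\frac12\log\log T-C,\qquad
\Phi^\pm\Big(\frac K{\log T}\Big)\le\frac12\log\frac{\log T}K+C .
\]
Choose $K$ so that $\frac12\log K=2C+3$.
By Lemma \ref{llit},
\[
\frac{2\pi}T\int_0^{K/\log T}N^\pm(u,T)\,du\ge3-o(1).
\]
By \eqref{total}, the range $u\le1/\log T$ contributes at most $1+o(1)$.
Since $N^\pm(u,T)$ is non-increasing in $u$, we conclude that
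\[
N^\pm\Big(\frac1{\log T},T\Big)\ge\frac{T\log T}{2\pi K}.
\]
This proves the theorem.
Corollary \ref{cmain} follows from it, Lemma \ref{ladm} and \eqref{total}.
\qed

\subsection{Proof of Theorem \ref{thor}}
Fix a sign for which the formula is asserted, and let $Z=Z^\pm$.
By Lemma \ref{ladm}, the type of $Z$ satisfies (A) or (B) for all large $T$, with a fixed $\eta$.
We first show that
\[
W=\sqrt{2\delta}\,Z(\tfrac12+\delta+it)
\]
converges in distribution to a standard complex Gaussian variable $\mathcal N$.

Fix $k$, take $S$ as in \eqref{mid}, and put $W_k=\sqrt{2\delta}\,S(1/2+\delta+it)$.
Our assumptions on $\delta$ give $X^{-2\delta}\to0$ and $Y^{-2\delta}\to1$.
By \eqref{head} and Lemma \ref{lms} (ii), $W-W_k\to0$ in probability.
The sum $\sqrt{2\delta}\,S^\omega(1/2+\delta)$ has independent rotation-invariant terms that tend to $0$ uniformly, and its variance tends to $1$ by \eqref{cov}.
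Its moments therefore tend to those of $\mathcal N$.
By \eqref{mid},
\[
\E_TW_k^r\overline{W_k}^{\,r'}\to\E\,\mathcal N^r\overline{\mathcal N}^{\,r'}\qquad(r,r'\le k).
\]
The laws of $W$ are tight, and any subsequential limit is also a limit of the laws of $W_k$.
By uniform integrability, such a limit has the same mixed moments as $\mathcal N$ for $r,r'<k$.
Since $k$ is arbitrary and the Gaussian law is determined by its moments, $W$ converges in distribution to $\mathcal N$.

By Proposition \ref{plog}, $\log|W|$ is bounded in mean square, and hence uniformly integrable.
Therefore
\[
\Phi^\pm(\delta)=\frac12\log\frac1{2\delta}+\E\log|\mathcal N|+o(1).
\]
Fix $b>1$.
The same formula holds with $\delta$ replaced by $b\delta$ or by $\delta/b$.
By Lemma \ref{llit}, the integrals of $N^\pm(u,T)$ over $[\delta/b,\delta]$ and over $[\delta,b\delta]$ are both $(\log b+o(1))T/(4\pi)$.
By monotonicity,
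\[
\frac{\log b}{b-1}+o(1)\le\frac{4\pi\delta}{T}N^\pm(\delta,T)\le\frac{\log b}{1-1/b}+o(1).
\]
Letting $b\to1$ completes the proof.
\qed

\end{document}
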